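\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem*{que}{Question}
\newtheorem{ThmIntro}{Theorem}
\newtheorem{CorIntro}[ThmIntro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{Orga}{Organization}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\GG}{\mathcal G}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\HFD}{H_{\mathrm{FD}}}
\newcommand{\HT}{H_{\mathrm T}}
\DeclareMathOperator{\krull}{Krull}
\DeclareMathOperator{\frob}{Frob}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\capa}{cap}

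\begin{document}
\title{Metabelian groups with Shalom's property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a finitely generated metabelian group with torsion derived subgroup a real number, its Frobenius dimension, which is at most its Krull dimension. We prove that Shalom's property $\HFD$ holds when this number is less than $2$ and fails when it is greater than $2$. This produces amenable groups with property $\HFD$ on which the simple random walk is not Liouville, answering a question of Brieussel--Zheng and Erschler--Zheng. For instance, the $k$-dimensional Baumslag group over $\F_2$ has property $\HFD$ exactly when $k\le 4$. We also show that every finitely generated metabelian group with torsion derived subgroup embeds in one that has property $\HFD$ and the same Krull dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

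Let $G$ be a finitely generated group, and let $\mu$ be a symmetric probability measure on $G$ with finite generating support. The \emph{simple random walk} driven by $\mu$ is obtained by multiplying independent increments of law $\mu$ on the right. We write $p_{2n}^G$ for its probability of return at time $2n$, considered up to the usual equivalence $\sim$ that allows constant factors in the value and in the time. A function $h$ on $G$ is \emph{harmonic} if $h(g)=\sum_s\mu(s)h(gs)$ for all $g$. The walk is \emph{Liouville} if all bounded harmonic functions are constant.

Unitary representations are a source of unbounded harmonic functions. A \emph{cocycle} for a representation $(\pi,\HH)$ is a map $b:G\to\HH$ such that $b(gg')=b(g)+\pi(g)b(g')$. The \emph{reduced cohomology} $\overline H^1(G,\pi)$ is the space of cocycles modulo pointwise limits of the coboundaries $g\mapsto\pi(g)\xi-\xi$. Each class contains exactly one harmonic cocycle. The group $G$ has \emph{property $\HFD$} if every $\pi$ with $\overline H^1(G,\pi)\ne0$ has a non-zero finite-dimensional subrepresentation. It has the stronger \emph{property $\HT$} if every such $\pi$ has a non-zero invariant vector.

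\medskip

These properties were introduced by Shalom \cite{Sha}. He proved that $\HFD$ is a quasi-isometry invariant of amenable groups, and that an infinite amenable group with $\HFD$ virtually surjects onto $\Z$. The property is also the key to Ozawa's proof of Gromov's theorem \cite{Oza}.

It is known to hold for polycyclic groups and for $(\Z/2\Z)\wr\Z$ \cite{Sha}, for solvable groups of finite Pr\"ufer rank \cite{CT}, for groups with a cautious random walk \cite{EO,EZ}, and for extensions of locally normally finite groups by $\Z$ \cite{BZ}. It fails for $\Z\wr\Z$ \cite{Sha}, and for $(\Z/2\Z)\wr\Z^k$ when $k\ge3$ \cite{BZ}. The last example refutes Shalom's conjecture that a solvable group has $\HFD$ exactly when its Hirsch length is finite. Thus $\HFD$ has appeared so far as a property of small amenable groups. Both \cite{BZ} and \cite{EZ} raise the problem of finding an amenable group with $\HFD$ whose simple random walk is not Liouville.

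\medskip

For a metabelian group $G$, the natural measure of size is the Krull dimension $\krull(G)$. When $[G,G]$ is infinite, this is the dimension of the $\Z G_{ab}$-module $[G,G]$. Jacoboni \cite{Jac} proved that $p^G_{2n}\succsim\exp(-n^{1/3})$ if and only if $\krull(G)\le1$. She also proved that a split metabelian group with infinite torsion derived subgroup satisfies
\begin{equation}\label{eq-return}
p_{2n}^G\sim\exp\big(-n^{\frac k{k+2}}\big),\qquad k=\krull(G).
\end{equation}
For linear groups in positive characteristic, Erschler and Frisch \cite{EF} showed that the Liouville property breaks down exactly in dimension $3$. In view of the lamplighter groups, one might expect the Krull dimension to govern Shalom's property as well.

\begin{que}
Which finitely generated metabelian groups have property $\HFD$? Are they all Liouville?
\end{que}

We show that, when $[G,G]$ is torsion, the property is governed by a finer invariant, which need not be an integer. Let $\pp$ be an associated prime of the module $[G,G]$. The domain $R=\Z G_{ab}/\pp$ has prime characteristic $p$ and is spanned by the image $\Gamma$ of $G_{ab}$. Let $\theta_j$ be the smallest proportion of the cosets of $\Gamma^{p^j}$ that one must delete from $\Gamma$ so that the remaining elements no longer span $R$. The \emph{Frobenius dimension} of $G$ is
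\[
\frob(G)=\max_{\pp}\ \lim_{j\to\infty}\frac{-\log_p\theta_j}{j}.
\]
It satisfies $0\le\frob(G)\le\krull(G)$, with equality on the right for $(\Z/p\Z)\wr\Z^k$.

\begin{ThmIntro}\label{thm-main}
Let $G$ be a finitely generated metabelian group whose derived subgroup is torsion.
\begin{enumerate}
\item If $\frob(G)<2$, then $G$ has property $\HT$, hence property $\HFD$.
\item If $\frob(G)>2$, then $G$ does not have property $\HFD$.
\end{enumerate}
\end{ThmIntro}

The $k$-dimensional \emph{Baumslag group} over $\F_2$ is
\[
B_k=\F_2\big[X_1^{\pm1},(1+X_1)^{\pm1},\dots,X_k^{\pm1},(1+X_k)^{\pm1}\big]\rtimes\Z^{2k},
\]
where the generators of $\Z^{2k}$ act by multiplication by the $X_i$ and the $1+X_i$. It is finitely presented \cite{Bau}, has Krull dimension $k$ and contains $(\Z/2\Z)\wr\Z^k$. We find that $\frob(B_k)=k\log_2\frac43$.

\begin{ThmIntro}\label{thm-baumslag}
The group $B_k$ has property $\HFD$ if and only if $k\le4$. In particular, $B_3$ and $B_4$ are finitely presented amenable groups with property $\HFD$ on which no simple random walk is Liouville.
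\end{ThmIntro}

Such examples are abundant, as the following embedding theorem shows.

\begin{ThmIntro}\label{thm-embedding}
\leavevmode
\begin{enumerate}
\item Every finitely generated metabelian group with torsion derived subgroup embeds in a finitely generated metabelian group with property $\HT$ and the same Krull dimension.
\item Every finitely generated amenable linear group in positive characteristic embeds in a finitely generated amenable linear group with property $\HFD$.
\end{enumerate}
\end{ThmIntro}

\begin{CorIntro}\label{cor-return}
For every $k\ge3$, there is a finitely generated metabelian group with property $\HT$ on which no simple random walk is Liouville, and whose return probability is equivalent to $\exp(-n^{\frac k{k+2}})$.
\end{CorIntro}

Here is the idea of the proof of Theorem \ref{thm-main}. A character of $[G,G]$ defines a configuration on a lattice $\Z^d$ that surjects onto $G_{ab}$. The Frobenius endomorphism makes the space of configurations self-similar, and $\frob(G)$ is the codimension of the thinnest possible support. The random walk on $\Z^d$ must hit supports of codimension less than $2$, and this forces harmonic cocycles to vanish on $[G,G]$. It can avoid supports of larger codimension, and these give rise to cohomology.

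We leave two cases open. We settle the critical value $\frob(G)=2$ only under an additional hypothesis (Remark \ref{rem-critical}). We do not treat derived subgroups with elements of infinite order, where no Frobenius endomorphism is available.

\begin{Orga}
Section \ref{sec-frob} defines the Frobenius dimension and computes it in examples. Section \ref{sec-prelim} gathers classical facts and shows that the Frobenius dimension can be lowered by an embedding. Section \ref{sec-config} studies the supports of configurations. The two parts of Theorem \ref{thm-main} are proved in Sections \ref{sec-vanishing} and \ref{sec-nonvanishing}, and the remaining statements in Section \ref{sec-appl}.
\end{Orga}

\section{Frobenius dimension}\label{sec-frob}

All rings are commutative with one. We use the standard facts on associated primes found in \cite[Chapter 3]{Eis}.

\subsection{Frobenius dimension of a ring}

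\begin{defn}
A \emph{marked domain} is a pair $(R,\Gamma)$, where $R$ is a domain of prime characteristic $p$ and $\Gamma$ is a finitely generated subgroup of $R^\times$ that spans $R$ over $\F_p$. Given a non-zero linear form $\ell:R\to\F_p$, consider the proportion of the cosets of $\Gamma^{p^j}$ in $\Gamma$ on which $\ell$ is not identically zero. We denote by $\theta_j=\theta_j(R,\Gamma)$ the minimum of this proportion over all such $\ell$.
\end{defn}

For $q=p^j$, the subring $R^q$ of $q$-th powers is spanned by $\Gamma^q$. Hence $R$ is a finitely generated $R^q$-module, and the span of a union of cosets of $\Gamma^q$ is an $R^q$-submodule.

\subsubsection{Configurations}
Choose a surjective homomorphism $\Z^d\to\Gamma$, $v\mapsto x^v$, with $d\ge3$. It presents $R$ as $\Lambda/\pp$, where $\Lambda=\Z[X_1^{\pm1},\dots,X_d^{\pm1}]$. The ring $\Lambda$ acts on functions $c:\Z^d\to\F_p$ by $(X^uc)(v)=c(v+u)$.

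A \emph{configuration} is a function of the form $c(v)=\ell(x^v)$ with $\ell$ a linear form on $R$. Equivalently, it is a function killed by $\pp$. Configurations form a compact translation-invariant subset of $\F_p^{\Z^d}$.

Let $N_j(c)$ be the number of cosets of $p^j\Z^d$ that meet $\supp c$, and let $w_j$ be the minimum of $N_j(c)$ over the non-zero configurations. The image of $v+p^j\Z^d$ is $x^v\Gamma^{p^j}$, so
\[
w_j=p^{jd}\theta_j .
\]
The first part of the next lemma is the self-similarity familiar from Ledrappier's example \cite{Led}.

\begin{lem}\label{lem-decimation}
Let $c$ be a configuration.
\begin{enumerate}
\item For $a\in\Z^d$ and $q=p^i$, the function $v\mapsto c(a+qv)$ is a configuration.
\item We have $N_{i+j}(c)\ge N_i(c)\,w_j$. In particular, $\theta_{i+j}\ge\theta_i\theta_j$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $r\mapsto\ell(x^ar^q)$ is $\F_p$-linear, which gives (1). Hence every coset of $p^i\Z^d$ that meets $\supp c$ contains at least $w_j$ cosets of $p^{i+j}\Z^d$ that meet $\supp c$.
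\end{proof}

\begin{defn}
The \emph{Frobenius dimension} of $(R,\Gamma)$ is
\[
\frob(R,\Gamma)=\lim_{j\to\infty}\frac{-\log_p\theta_j}j=\inf_{j\ge1}\frac{-\log_p\theta_j}j .
\]
We call $(R,\Gamma)$ \emph{thick} if $\theta_j\ge p^{-2j}$ for some $j\ge1$.
\end{defn}

The limit exists and equals the infimum by Lemma \ref{lem-decimation}. If $\frob(R,\Gamma)<2$, then $(R,\Gamma)$ is thick. A configuration of a quotient of $R$ is a configuration of $R$. Therefore \emph{a quotient of a thick marked domain by a prime ideal is thick}.

\subsubsection{Comparison with the Krull dimension}

\begin{prop}
We have $0\le\frob(R,\Gamma)\le\krull(R)$.
\end{prop}

\begin{proof}
Let $k=\krull(R)$ and $q=p^j$. By Noether normalization, $R$ is generated by some number $C$ of elements over a polynomial ring in $k$ variables. It is then generated by $Cq^k$ elements over $R^q$.

Let $Z$ be a union of cosets of $\Gamma^q$ whose span $W$ is proper. By Nakayama's lemma, there is a maximal ideal $\mathfrak n$ of $R^q$ with $W+\mathfrak nR\ne R$. The $R^q/\mathfrak n$-vector space $R/\mathfrak nR$ has a basis $B\subset\Gamma$ with at most $Cq^k$ elements. Every translate $\gamma B$ is again a basis, so it is not contained in $Z$. Averaging over $\gamma\in\Gamma/\Gamma^q$ shows that the complement of $Z$ has proportion at least $1/\#B$. Thus $\theta_j\ge C^{-1}q^{-k}$.
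\end{proof}

\subsection{Frobenius dimension of a metabelian group}

Let $G$ be a finitely generated metabelian group and assume that $M=[G,G]$ is torsion. As $M$ is a finitely generated $\Z G_{ab}$-module, it has finite exponent. Each associated prime $\pp$ of $M$ therefore gives a marked domain, namely $\Z G_{ab}/\pp$ together with the image of $G_{ab}$. We call these the \emph{marked domains of $G$}.

\begin{defn}
The \emph{Frobenius dimension} $\frob(G)$ is the maximum of the Frobenius dimensions of the marked domains of $G$. It is $0$ if $G$ is abelian.
\end{defn}

\subsection{Examples}

If $(R,\Gamma)$ is a marked domain with $\Gamma\neq 1$, the derived subgroup of $R\rtimes\Gamma$ is a non-zero ideal of $R$. Hence $\frob(R\rtimes\Gamma)=\frob(R,\Gamma)$.

\subsubsection{Wreath products}
For $(\Z/p\Z)\wr\Z^k$, the elements of $\Gamma=\Z^k$ form a basis of $R$. So $\theta_j=p^{-jk}$ and the Frobenius dimension is $k$.

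\subsubsection{Baumslag groups}

\begin{prop}\label{prop-baumslag}
For the group $B_k$ we have $\theta_j=(3/4)^{jk}$. Thus $\frob(B_k)=k\log_2\frac43$.
\end{prop}

\begin{proof}
We count cosets in $\Gamma=\Z^{2k}$ and start with $k=1$. Let $A=\F_2[X^{\pm1},(1+X)^{\pm1}]$, so that $A=A^2\oplus A^2X$. The non-trivial cosets of $\Gamma^2$ are those of $X$, $1+X$ and $X+X^2$. Each of these elements is congruent to $X$ modulo $A^2$, so together with $1$ it generates $A$ over $A^2$. Multiplying by units, we see that any two distinct cosets of $\Gamma^2$ span $A$. A non-zero form therefore vanishes on at most one coset, and $\theta_1\ge3/4$.

Conversely, let $\ell$ be the constant coefficient of the Laurent expansion at $X=0$, and let $q=2^j$. The cosets of $\Gamma^q$ are represented by the elements $X^{-a}(1+X)^b$ with $0\le a,b<q$. The exponents occurring in such an element lie strictly between $-q$ and $q$, while the elements of $\Gamma^q$ are series in $X^q$. So $\ell$ vanishes on the coset unless $\binom ba$ is odd. By Lucas' theorem this happens for $3^j$ pairs $(a,b)$, whence $\theta_j\le(3/4)^j$.

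For general $k$, the ring is $A^{\otimes k}$, and the form $\ell^{\otimes k}$ gives $\theta_j\le(3/4)^{jk}$. Let $c$ be any non-zero configuration on $\Z^2\times\Z^{2k-2}$. Some slice $c(\cdot,v')$ is a non-zero configuration of $A$, so its support contains three points $v$ that are distinct modulo $2$. For each of them, $c(v,\cdot)$ is a non-zero configuration of $A^{\otimes(k-1)}$. By induction, $\theta_1\ge(3/4)^k$. Lemma \ref{lem-decimation} completes the proof.
\end{proof}

\section{Preliminaries}\label{sec-prelim}

\subsection{Generalities on Shalom's property}\label{ssec-shalom}

Properties $\HFD$ and $\HT$ do not involve $\mu$, so we may choose this measure. We fix a list $s_1,\dots,s_d$ of generators of $G$ with $d\ge3$, repetitions being allowed, and set
\[
\mu=\frac1{2d}\sum_{i=1}^d\big(\delta_{s_i}+\delta_{s_i^{-1}}\big).
\]
The list defines a surjection $\Z^d\to G_{ab}$. The image of the random walk in $G_{ab}$ lifts to the nearest-neighbour walk $(S_n)$ on $\Z^d$.

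A cocycle $b$ is harmonic if and only if $\sum_s\mu(s)b(s)=0$. Harmonic cocycles form the orthogonal complement of the coboundaries, and hence a copy of $\overline H^1(G,\pi)$ (see \cite{Gui} and \cite[Section 2]{BZ}). So $G$ has property $\HT$ if and only if every harmonic cocycle for a representation without non-zero invariant vectors is zero.

On an abelian group, every cocycle satisfies
\begin{equation}\label{eq-commute}
(\pi(g)-1)b(g')=(\pi(g')-1)b(g).
\end{equation}
Averaging over $g'$ shows that the values of a harmonic cocycle are fixed by $\sum\mu(s)\pi(s)$, hence invariant. Thus finitely generated abelian groups have property $\HT$.

\subsection{Potential theory on $\Z^d$}\label{ssec-potential}

Let $d\ge3$, let $Q_r=[-r,r]^d\cap\Z^d$, and let $\GG$ be the Green function of $(S_n)$. A subset of $\Z^d$ is \emph{recurrent} if, from any starting point, the walk visits it infinitely often almost surely. We use the following classical facts (see \cite[Chapters 1 and 2]{Law}).
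\begin{enumerate}
\item Non-negative harmonic functions on $\Z^d$ are constant.
\item We have $\GG(v)\asymp(1+|v|)^{2-d}$. In particular, if $f\ge0$ and $\GG*f$ is finite at one point, then it is finite everywhere.
\item If a finite set $K$ carries a probability measure $\lambda$ with $\GG*\lambda\le U$, then its capacity satisfies $\capa(K)\ge1/U$.
\item (Wiener's test.) A set $K$ is recurrent if and only if
\[
\sum_n2^{-n(d-2)}\capa(K\cap Q_{2^n})=\infty .
\]
\end{enumerate}
Wiener's test is usually stated with annuli. The two forms are equivalent because capacity is monotone and subadditive.

\subsection{An embedding theorem that lowers the Frobenius dimension}

\begin{lem}\label{lem-localize}
Let $(R,\Gamma)$ be a marked domain and let $\varepsilon>0$. There are non-zero elements $f_1,\dots,f_r$ of $R$ such that
\[
R'=R[f_1^{-1},\dots,f_r^{-1}],\qquad\Gamma'=\langle\Gamma,f_1,\dots,f_r\rangle
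\]
satisfy $\frob(R',\Gamma')<\varepsilon$.
\end{lem}

\begin{proof}
If $R$ is finite, its Frobenius dimension is already $0$. Otherwise, let $K$ be its fraction field and let $e_0,\dots,e_{n-1}$ be a basis of $K$ over the infinite field $K^p$. Choose distinct $t_1,\dots,t_N\in K^p$, with $N>n$, and set $\gamma_i=\sum_lt_i^le_l$. By the Vandermonde determinant, any $n$ of the $\gamma_i$ form a basis of $K$ over $K^p$. After multiplying them by $p$-th powers, we may assume that they lie in $R$.

Since $R$ is a finitely generated $R^p$-module, for each $n$-element subset $I$ of $\{1,\dots,N\}$ there is a non-zero $f_I\in R$ such that $f_I^pR\subset\sum_{i\in I}R^p\gamma_i$. We invert all the $\gamma_i$ and all the $f_I$. As $R'$ is generated by $R$ over $R'^p$, any $n$ of the $\gamma_i$ generate $R'$ over $R'^p$.

Let $Z$ be a union of cosets of $\Gamma'^p$ on which a non-zero form vanishes. For every $\gamma\in\Gamma'$, at most $n-1$ of the elements $\gamma\gamma_1,\dots,\gamma\gamma_N$ lie in $Z$. Averaging over $\gamma\in\Gamma'/\Gamma'^p$ gives $\theta_1(R',\Gamma')\ge1-(n-1)/N$. It remains to take $N$ large.
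\end{proof}

\begin{prop}\label{prop-embedding}
Let $G$ be a finitely generated metabelian group with torsion derived subgroup, and let $\varepsilon>0$. Then $G$ embeds in a group $G'$ of the same kind with $\krull(G')=\krull(G)$ and $\frob(G')<\varepsilon$.
\end{prop}

\begin{proof}
If $[G,G]$ is finite, take $G'=G$. Otherwise, set $Q=G_{ab}$. By Jacoboni's version of the Kaloujnine--Krasner theorem \cite[Section 3.3]{Jac}, $G$ embeds in a group $B\rtimes Q$, where $B$ is a finitely generated $\Z Q$-module with the same associated primes as $[G,G]$. In particular $B$ is torsion. Primary decomposition embeds $B$ in a finite direct sum $\bigoplus B_i$, where each $B_i$ has a single associated prime $\pp_i$ and these primes are those of $B$.

Apply Lemma \ref{lem-localize} to $\Z Q/\pp_i$, and lift the resulting elements to $f_1,\dots,f_{r_i}\in\Z Q$. They lie outside $\pp_i$, so they are not zero divisors on $B_i$. Hence $B_i$ embeds in the module $B_i'$ obtained by inverting them. This is a finitely generated module over the group ring of $Q_i=Q\times\Z^{r_i}$, the new generators acting by the $f_l$. It has a single associated prime, whose marked domain is the one given by the lemma.

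The group $G'=\prod_i(B_i'\rtimes Q_i)$ contains $G$. Its derived subgroup is a submodule of $\bigoplus B_i'$, so $\frob(G')<\varepsilon$. Inverting finitely many non-zero elements does not change the dimension of a finitely generated domain over a field. Therefore $\krull(G')=\krull(G)$.
\end{proof}

\section{Special configurations}\label{sec-config}

In this section $(R,\Gamma)$ is a marked domain, and $\Z^d\to\Gamma$ is any surjection with $d\ge3$. A \emph{cube of side $r$} is a translate of $\{1,\dots,r\}^d$.

\subsection{Recurrent supports}

\begin{prop}\label{prop-recurrent}
If $(R,\Gamma)$ is thick, the support of every non-zero configuration is recurrent.
\end{prop}

\begin{proof}
Choose $q=p^j$ with $j\geq 1$ such that $w=w_j\ge q^{d-2}$. The configurations that do not vanish at $0$ form a compact set, and the support of each one contains $w$ points that are distinct modulo $q$. By compactness, there is an integer $D$ such that these points can always be found in $Q_D$.

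Let $c$ be a non-zero configuration. After a translation, we may assume that $c(0)\ne0$. We define a random sequence $(v_i)$ in $\supp c$, starting from $v_0=0$. Given $v_i$, the function $u\mapsto c(v_i+q^iu)$ is a configuration by Lemma \ref{lem-decimation}, and it does not vanish at $0$. Fix $w$ points of its support that lie in $Q_D$ and are distinct modulo $q$. Let $u_i$ be chosen uniformly among them, and set
\[
v_{i+1}=v_i+q^iu_i .
\]
The law $\lambda_J$ of $v_J$ is carried by $\supp c\cap Q_{Dq^J}$.

Let $0\le i\le J$ and condition on $v_0,\dots,v_i$. The value of $v_J$ determines $u_i,\dots,u_{J-1}$ successively, by reduction modulo $q^{i+1},\dots,q^J$. So each value has conditional probability at most $w^{i-J}$. Moreover $v_J\in v_i+q^i\Z^d$, and a cube of side $q^i$ contains exactly one point of this coset. Consequently, every cube of side $q^i$ has $\lambda_J$-measure at most $q^{(i-J)(d-2)}$.

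Summing over the scales $q^i$, we obtain
\[
\GG*\lambda_J\le C\sum_{i=0}^Jq^{-i(d-2)}q^{(i-J)(d-2)}=C(J+1)\,q^{-J(d-2)},
\]
with $C$ independent of $J$. Hence $\capa(\supp c\cap Q_{Dq^J})\ge q^{J(d-2)}/(C(J+1))$. For large $n$, the $n$-th term of the series in Wiener's test is thus bounded below by a constant times $1/n$, and the series diverges.
\end{proof}

\subsection{Sparse supports}

For $\delta>0$, call a subset of $\Z^d$ \emph{$\delta$-sparse} if there is a constant $C$ such that it has at most $Cr^\delta$ points in every cube of side $r$, for all $r\ge1$. If $K$ is $\delta$-sparse and $\delta<d-2$, then summing over dyadic scales gives
\begin{equation}\label{eq-green}
\sup\,\GG*1_K<\infty,
\end{equation}
with a bound that depends only on $C$, $\delta$ and $d$.

The next proof is modelled on Furstenberg's construction of micro-sets \cite{Fur}.

\begin{prop}\label{prop-sparse}
For every $\delta>d-\frob(R,\Gamma)$, there is a non-zero configuration whose support is $\delta$-sparse.
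\end{prop}

\begin{proof}
We have $\lim w_j^{1/j}=p^{d-\frob(R,\Gamma)}<p^\delta$, and in particular $\delta>0$. We claim that for every $T\ge1$ there is a non-zero configuration $c$ with
\begin{equation}\label{eq-uniform}
N_t(c)\le p^{\delta t}\qquad(1\le t\le T).
\end{equation}
Suppose that this fails for some $T$. We show by induction that $w_j\ge p^{\delta(j-T)}$ for all $j$, which contradicts the value of the limit. This is clear for $j\le T$. If $j>T$ and $c\neq 0$, choose $t\le T$ with $N_t(c)>p^{\delta t}$. Lemma \ref{lem-decimation} gives $N_j(c)\ge p^{\delta t}w_{j-t}\ge p^{\delta(j-T)}$, as required.

Translate the configurations given by the claim so that they do not vanish at $0$, and take a limit point as $T\to\infty$. Since $N_t$ is lower semicontinuous, the limit $c$ satisfies \eqref{eq-uniform} for all $t$. The points of a cube of side $p^t$ are distinct modulo $p^t$, so at most $p^{\delta t}$ of them belong to $\supp c$.
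\end{proof}

\section{Vanishing of reduced cohomology via bounded harmonic functions}\label{sec-vanishing}

Let $G$ be a finitely generated group, with $\mu$ as in Section \ref{ssec-shalom}, and let $A$ be an abelian normal subgroup centralized by $[G,G]$. Then $\Z^d$ acts on $A$ and on its compact dual $\widehat A$, through $G_{ab}$. For $\chi\in\widehat A$, a function $h$ on $G$ is \emph{$\chi$-equivariant} if $h(ag)=\chi(a)h(g)$ for all $a\in A$ and $g\in G$.

\subsection{From cocycles to bounded harmonic functions}

\begin{prop}\label{prop-bounded}
Assume that, for every $\chi\ne1$, the only bounded harmonic $\chi$-equivariant function is zero. If $\pi$ has no non-zero $A$-invariant vector, then every harmonic cocycle $b$ for $\pi$ is zero.
\end{prop}

\begin{proof}
We may assume that $\HH$ is separable. The spectral theorem gives
\[
\HH=\int_{\widehat A}^\oplus\HH_\chi\,d\lambda(\chi),
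\]
where $\lambda$ is a probability measure with $\lambda(\{1\})=0$, the spaces $\HH_\chi$ are non-zero, and $a\in A$ acts on $\HH_\chi$ by the scalar $\chi(a)$. The operators $\pi(g)$ transform the spectral projections according to the action of $G$ on $\widehat A$. Hence $\lambda$ is quasi-invariant, and $\pi$ extends to all measurable sections modulo null sets.

Let $\kappa$ be the Koopman representation on $L^2(\lambda)$, extended to measurable functions. It preserves positivity and factors through $G_{ab}$. Writing $|\xi|$ for the pointwise norm of a section, we have
\[
|\pi(g)\xi|=\kappa(g)|\xi| .
\]

\smallskip
\emph{Step 1: $b$ is the coboundary of a measurable section.}
By \eqref{eq-commute} applied to $A$, the formula
\[
F(\chi)=\frac{b(a)(\chi)}{\chi(a)-1}\qquad(\chi(a)\ne1)
\]
is almost everywhere independent of $a\in A$. It defines a measurable section $F$, and $b(a)=\pi(a)F-F$ for all $a\in A$. The cocycle $b'(g)=b(g)-(\pi(g)F-F)$ vanishes on $A$. Thus
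\[
\pi(a)b'(g)=b'(ag)=b'(g\cdot g^{-1}ag)=b'(g).
\]
As $\lambda(\{1\})=0$, this forces $b'=0$. So $b(g)=\pi(g)F-F$ for all $g\in G$, and harmonicity reads $\sum_s\mu(s)\pi(s)F=F$. For almost every $\chi$, the function
\[
h_\chi:G\to\HH_\chi,\qquad h_\chi(g)=(\pi(g)F)(\chi)
\]
is therefore harmonic and $\chi$-equivariant. We shall prove that it is bounded.

\smallskip
\emph{Step 2: an energy estimate.}
We use a form of Kato's inequality. Set $U=|F|$ and $P=\sum_s\mu(s)\kappa(s)$. The triangle inequality gives
\[
\sigma:=PU-U\ge0 .
\]
The functions $\beta_s=\kappa(s)U-U$ satisfy $|\beta_s|\le|b(s)|$. So they belong to $L^2(\lambda)$, and so does $\sigma=\sum_s\mu(s)\beta_s$. Since $\beta_{s^{-1}}=-\kappa(s^{-1})\beta_s$, every real $\xi\in L^2(\lambda)$ satisfies
\[
2\langle\sigma,\xi\rangle=\sum_s\mu(s)\langle\beta_s,\xi-\kappa(s)\xi\rangle .
\]
By the Cauchy--Schwarz inequality, $\langle\sigma,\xi\rangle^2\le C\langle(1-P)\xi,\xi\rangle$ for some constant $C$.

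Take $\xi=(1-rP)^{-1}\sigma$ with $0<r<1$. As $P$ is a self-adjoint contraction, $1-P\le2(1-rP)$. It follows that $\langle\sigma,\xi\rangle^2\le2C\langle\sigma,\xi\rangle$, and so $\langle\sigma,\xi\rangle\le2C$. All the functions $P^n\sigma$ are non-negative, so letting $r$ tend to $1$ yields
\[
\int\sigma\,W\,d\lambda\le2C,\qquad\text{where }W=\sum_{n\ge0}P^n\sigma .
\]
In particular, $W$ is finite almost everywhere on $\{\sigma>0\}$.

\smallskip
\emph{Step 3: conclusion.}
For $v\in\Z^d$, denote by $u_\chi(v)$, $\sigma_\chi(v)$ and $W_\chi(v)$ the values at $\chi$ of $\kappa(v)U$, $\kappa(v)\sigma$ and $\kappa(v)W$. For almost every $\chi$, we have $W_\chi=\GG*\sigma_\chi$, and this function is finite at every point where $\sigma_\chi>0$. Hence it is finite everywhere, whether or not $\sigma_\chi$ is identically zero.

The average of $u_\chi$ over the neighbours of $v$ is $u_\chi(v)+\sigma_\chi(v)$, and that of $W_\chi$ is $W_\chi(v)-\sigma_\chi(v)$. So $u_\chi+W_\chi$ is a non-negative harmonic function on $\Z^d$, hence a constant. It follows that $u_\chi$ is bounded.

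Now $|h_\chi(g)|=u_\chi(v)$ whenever $g$ and $v$ have the same image in $G_{ab}$. Thus $h_\chi$ is bounded, and by assumption all its coordinates vanish. We conclude that $F=0$ and $b=0$.
\end{proof}

\subsection{Recurrence kills equivariant harmonic functions}

The following argument is in the spirit of the treatment of lamplighter groups by Kaimanovich and Vershik \cite{KV}. We write $X^va$ for the action of $v\in\Z^d$ on $a\in A$.

\begin{lem}\label{lem-kill}
Let $\chi\in\widehat A$, and let $a\in A$ have finite order. If the set
\[
\{v\in\Z^d\mid\chi(X^va)\ne1\}
\]
is recurrent, then every bounded harmonic $\chi$-equivariant function $h$ is zero.
\end{lem}

\begin{proof}
Let $(Y_n)$ be the random walk started at $g\in G$, and let $(S_n)$ be the lift of its image in $G_{ab}$. The bounded martingale $h(Y_n)$ converges almost surely to a limit $h_\infty$, and $h(g)=\E h_\infty$.

Choose $r$ such that $\alpha=\mu^{*r}(a)>0$. Then
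\[
\alpha\,\E|h(Y_na)-h(Y_n)|^2\le\E|h(Y_{n+r})-h(Y_n)|^2 .
\]
The right-hand side is summable in $n$, by orthogonality of martingale increments. So, almost surely,
\[
h(Y_na)-h(Y_n)=\big(\chi(X^{S_n}a)-1\big)h(Y_n)\longrightarrow0 .
\]
For infinitely many $n$, the number $\chi(X^{S_n}a)$ is a non-trivial root of unity whose order divides that of $a$. Hence $h_\infty=0$ and $h(g)=0$.
\end{proof}

\subsection{Proof of the first part of Theorem \ref{thm-main}}

Say that a normal subgroup $A$ of $G$ has \emph{type $(R,\Gamma)$} if it is isomorphic to the additive group of $R$, in such a way that $G$ acts by multiplication through a surjective homomorphism $G\to\Gamma$.

\begin{prop}\label{prop-extension}
Let $G$ be a finitely generated group with a normal subgroup $A$ of type $(R,\Gamma)$, where $(R,\Gamma)$ is thick. If $G/A$ has property $\HT$, then so does $G$.
\end{prop}

\begin{proof}
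A non-trivial character of $A=R$ has the form $\chi=\exp(2\pi i\ell/p)$ for a non-zero linear form $\ell$. For the element $a=1$ of $R$, the set in Lemma \ref{lem-kill} is the support of the configuration $v\mapsto\ell(x^v)$. It is recurrent by Proposition \ref{prop-recurrent}. So the hypothesis of Proposition \ref{prop-bounded} holds.

Let $b$ be a harmonic cocycle for a representation without non-zero invariant vectors. By Proposition \ref{prop-bounded}, its component orthogonal to the space $\HH^A$ of $A$-invariant vectors is zero. So $b$ takes values in $\HH^A$, and its restriction to $A$ is a homomorphism. This homomorphism is zero because $A$ is torsion. Thus $b$ is a harmonic cocycle of $G/A$ in $\HH^A$, and $b=0$.
\end{proof}

Now let $G$ be a finitely generated metabelian group with torsion derived subgroup, and assume that all its marked domains are thick. This is the case if $\frob(G)<2$. The module $[G,G]$ has a finite filtration with factors $\Z G_{ab}/\qq$, where each $\qq$ is a prime containing an associated prime. These factors are quotients of the marked domains of $G$, so they are thick. Starting from the abelian group $G_{ab}$ and applying Proposition \ref{prop-extension} along the filtration, we find that $G$ has property $\HT$.\qed

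\begin{rem}\label{rem-critical}
The proof covers the critical value $\frob(G)=2$ whenever all the marked domains are thick, as happens for $(\Z/p\Z)\wr\Z^2$. The only groups with torsion derived subgroup that remain undecided have $\frob(G)=2$ and a marked domain with $\theta_j<p^{-2j}$ for all $j\ge1$.
\end{rem}

\section{Non-vanishing via the construction of invariant measures}\label{sec-nonvanishing}

In this section, $G$ is a finitely generated metabelian group such that $M=[G,G]$ is torsion and $\frob(G)>2$. We write $M$ additively and view it as a $\Lambda$-module, through the generators $s_1,\dots,s_d$. The group $\Z^d$ acts on $\widehat M$ by $(v\cdot\chi)(m)=\chi(X^vm)$. For $m\in M$, set
\[
O_m=\{\chi\in\widehat M\mid\chi(m)\ne1\}.
\]
This is a compact open subset of the locally compact space $\widehat M\smallsetminus\{1\}$, and these sets cover that space.

Brieussel and Zheng \cite[Proposition 4.1]{BZ} treated lamplighter groups over transient groups, using characters supported on a single lamp. In general there is no such character. We replace its orbit by an infinite invariant measure.

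\subsection{An invariant measure on sparse characters}

\begin{lem}\label{lem-character}
There are $\delta\in(0,d-2)$ and a non-trivial character $\chi_0$ of $M$ such that, for every $m\in M$, the set $\{v\mid v\cdot\chi_0\in O_m\}$ is $\delta$-sparse.
\end{lem}

\begin{proof}
Let $\pp\subset\Lambda$ be an associated prime of $M$ whose marked domain has Frobenius dimension greater than $2$. Proposition \ref{prop-sparse} provides $\delta\in(0,d-2)$ and a non-zero configuration $c$ with $\delta$-sparse support. All the functions in the module $\Lambda c$ have $\delta$-sparse support. This module contains a copy of $\Lambda/\qq$, for some prime $\qq\supset\pp$.

The prime $\qq$ lies in the support of $M$. By Nakayama's lemma, there is a non-zero homomorphism from $M$ to the fraction field of $\Lambda/\qq$. Clearing denominators gives a non-zero homomorphism $\psi:M\to\Lambda/\qq\subset\Lambda c$. Set $\chi_0(m)=\exp(2\pi i\,\psi(m)(0)/p)$. Then $\chi_0(X^vm)\ne1$ exactly when $v\in\supp\psi(m)$.
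\end{proof}

Let $Y$ be the closure of the orbit of $\chi_0$. Sparseness with a given constant is a closed condition. Hence, for each $m$,
\begin{equation}\label{eq-Y}
\text{the sets }\{v\mid v\cdot\chi\in O_m\}\text{ are $\delta$-sparse, uniformly in }\chi\in Y.
\end{equation}

\begin{lem}\label{lem-measure}
There is a non-zero $\Z^d$-invariant Radon measure $\nu$ on $\widehat M\smallsetminus\{1\}$ that is carried by $Y$.
\end{lem}

\begin{proof}
Let $O$ be the union of the sets $O_m$, where $m$ runs over a finite generating set of the module $M$. It is compact and open, and its translates cover $\widehat M\smallsetminus\{1\}$. Set
\[
n(r)=\#\{v\in Q_r\mid v\cdot\chi_0\in O\}.
\]
This function is non-decreasing, eventually positive and polynomially bounded. So for every $l\ge1$ there is $r_l>l$ such that
\[
0<n(r_l+l)\le(1+1/l)\,n(r_l-l).
\]
Consider the measures
\[
\nu_l=\frac1{n(r_l)}\sum_{v\in Q_{r_l}}\delta_{v\cdot\chi_0},
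\]
which satisfy $\nu_l(O)=1$. Fix $u\in\Z^d$ and a basis vector $e_i$. For large $l$ we have $\nu_l(u\cdot O)\le n(r_l+l)/n(r_l)\le2$, and
\[
|\nu_l-e_i\cdot\nu_l|(u\cdot O)\le\frac{n(r_l+l)-n(r_l-l)}{n(r_l)}\le\frac1l .
\]
Hence a subsequence converges vaguely to an invariant Radon measure $\nu$, carried by $Y$, with $\nu(O)=1$.
\end{proof}

Denote by $P$ the Markov operator of the nearest-neighbour walk, acting on functions on $Y$. It is a self-adjoint contraction of $L^2(\nu)$. The usual ground-state argument gives a Hardy inequality.

\begin{lem}\label{lem-hardy}
For every $m\in M$ there is a constant $C$ such that every real $\eta\in L^2(\nu)$ satisfies
\[
\int_{O_m}\eta^2\,d\nu\le C\,\langle(1-P)\eta,\eta\rangle .
\]
\end{lem}

\begin{proof}
By \eqref{eq-green} and \eqref{eq-Y}, the function $\Psi=1+\sum_{n\ge0}P^n1_{O_m}$ is bounded on $Y$ by some constant $C$. It satisfies $\Psi-P\Psi=1_{O_m}$. For $\chi'=\pm e_i\cdot\chi$, we have
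\[
2\eta(\chi)\eta(\chi')\le\eta(\chi)^2\frac{\Psi(\chi')}{\Psi(\chi)}+\eta(\chi')^2\frac{\Psi(\chi)}{\Psi(\chi')}.
\]
Average over the $2d$ neighbours and integrate. By invariance of $\nu$, this gives $\langle P\eta,\eta\rangle\le\int\eta^2\,(P\Psi/\Psi)\,d\nu$. Therefore $\langle(1-P)\eta,\eta\rangle\ge\int_{O_m}\eta^2\Psi^{-1}d\nu$.
\end{proof}

\subsection{Proof of the second part of Theorem \ref{thm-main}}

\subsubsection{The representation and the cocycle}
By \eqref{eq-Y}, no non-trivial character in $Y$ is fixed by $\Z^d$. So there are an index $i$ and an element $m\in M$ such that
\[
\nu(O_{m_0})>0,\qquad\text{where }m_0=(1-X_i)m .
\]
For $g\in G$, let $\bar g\in\Z^d$ be a lift of its image in $G_{ab}$. The map $\beta:G\to M$ given by $\beta(g)=gs_ig^{-1}s_i^{-1}$ satisfies
\[
\beta(gg')=\beta(g)+X^{\bar g}\beta(g'),\qquad\beta(m)=m_0 .
\]
The first identity shows that
\[
(\pi(g)f)(\chi)=\chi(\beta(g))\,f(\bar g\cdot\chi)
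\]
defines a representation of $G$ on measurable functions. It is unitary on $L^2(\nu)$. The function $b(g)=\pi(g)1-1$ is bounded and supported on $O_{\beta(g)}$, which has finite measure. So $b$ is a cocycle with values in $L^2(\nu)$.

\subsubsection{The cocycle is not a limit of coboundaries}
Suppose that $\pi(g)\xi_n-\xi_n\to b(g)$ for all $g$, with $\xi_n\in L^2(\nu)$. The functions $f_n=1-\xi_n$ then satisfy
\[
\|\pi(g)f_n-f_n\|_2\longrightarrow0\qquad(g\in G).
\]
Set $\eta_n=1-|f_n|$. This function belongs to $L^2(\nu)$, since $|\eta_n|\le|\xi_n|$, and
\[
|\eta_n(\bar g\cdot\chi)-\eta_n(\chi)|\le|\pi(g)f_n-f_n|(\chi).
\]
Hence $\langle(1-P)\eta_n,\eta_n\rangle\to0$. By Lemma \ref{lem-hardy}, $\eta_n$ tends to $0$ in $L^2(O_{m_0},\nu)$.

On the other hand, $\pi(m)f_n-f_n=(\chi(m_0)-1)f_n$. As $m_0$ has finite order, $|\chi(m_0)-1|$ is bounded below on $O_{m_0}$. So $|f_n|$ also tends to $0$ in $L^2(O_{m_0},\nu)$. Since $\eta_n+|f_n|=1$ and $\nu(O_{m_0})>0$, this is a contradiction. Thus $\overline H^1(G,\pi)\ne0$.

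\subsubsection{There is no finite-dimensional subrepresentation}
Let $\xi_1,\dots,\xi_N$ be an orthonormal basis of a finite-dimensional invariant subspace. The function $\sum|\xi_l|^2$ is $\Z^d$-invariant, so $\nu'=\sum|\xi_l|^2\nu$ is an invariant measure of total mass $N$. For any $m'\in M$, invariance and \eqref{eq-Y} give
\[
\nu'(O_{m'})=\frac1{\#Q_r}\int\#\{v\in Q_r\mid v\cdot\chi\in O_{m'}\}\,d\nu'(\chi)=O(r^{\delta-d}).
\]
Letting $r\to\infty$, we get $\nu'(O_{m'})=0$ for all $m'$, so $N=0$. Therefore $G$ does not have property $\HFD$.\qed

\section{Applications}\label{sec-appl}

\subsection{Groups that are not Liouville}

We use the theorem of Erschler and Frisch \cite[Corollary D]{EF} in the following special case. \emph{If $(R,\Gamma)$ is a marked domain of characteristic $p$ and $R\rtimes\Gamma$ contains $(\Z/p\Z)\wr\Z^3$, then no simple random walk on $R\rtimes\Gamma$ is Liouville.} In their terminology, this group of $2\times2$ matrices is its own basic block.

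\begin{proof}[Proof of Theorem \ref{thm-baumslag}]
We have $(4/3)^4=256/81<4$ and $(4/3)^5=1024/243>4$. By Proposition \ref{prop-baumslag}, $\frob(B_k)<2$ for $k\le4$ and $\frob(B_k)>2$ for $k\ge5$. The first assertion follows from Theorem \ref{thm-main}. For $k\ge3$, the group $B_k$ contains $(\Z/2\Z)\wr\Z^3$, which gives the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-return}]
Apply Lemma \ref{lem-localize} with $\varepsilon=2$ to $\F_p[X_1^{\pm1},\dots,X_k^{\pm1}]$, marked by its monomials. The resulting group $R'\rtimes\Gamma'$ has property $\HT$ by Theorem \ref{thm-main}. It contains $(\Z/p\Z)\wr\Z^k$, so no simple random walk on it is Liouville. It is split and has Krull dimension $k$, so its return probability is given by \eqref{eq-return}, that is, by \cite[Proposition 3]{Jac}.
\end{proof}

\begin{rem}
On a lamplighter group over $\Z^3$, the limit configuration of lamps gives many bounded harmonic functions that are equivariant under non-trivial characters of the lamp group. On the groups above, Proposition \ref{prop-recurrent} and Lemma \ref{lem-kill} show that there are none, although the Poisson boundary is non-trivial.
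\end{rem}

\subsection{Proof of Theorem \ref{thm-embedding}}

Part (1) follows from Proposition \ref{prop-embedding} and Theorem \ref{thm-main}.

For part (2), let $G$ be a finitely generated amenable linear group in characteristic $p$. By the Tits alternative and Mal'cev's theorem (see \cite{Weh}), $G$ has a normal subgroup $G_0$ of finite index that is upper triangular over an algebraically closed field. Let $\Gamma$ be generated by the non-zero entries of a finite symmetric generating set of $G_0$, and let $R$ be its span. By Lemma \ref{lem-localize}, we may enlarge $(R,\Gamma)$ so that it is thick.

The group $G_0$ lies in the group $T$ of upper triangular matrices over $R$ with diagonal entries in $\Gamma$. This group is generated by its diagonal subgroup and the elementary matrices $e_{ij}(1)$, so it is finitely generated. Order the positions $(i,j)$ above the diagonal by decreasing $j-i$. The unipotent matrices supported on initial segments of this order form a series of normal subgroups of $T$. Each factor has type $(R,\Gamma)$, and the quotient by the last term is abelian. Every direct power of $T$ has a series of the same kind, and hence has property $\HT$ by Proposition \ref{prop-extension}.

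By the Kaloujnine--Krasner theorem, $G$ embeds in $T\wr(G/G_0)$. This group is finitely generated, amenable and linear, and it contains a direct power of $T$ with finite index. It has property $\HFD$, by Shalom's theorem on the quasi-isometry invariance of this property among amenable groups \cite{Sha}.\qed

\end{document}
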